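\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\M}{\mathcal M}
\newcommand{\PM}{\mathcal{PM}}
\newcommand{\T}{\mathcal T}
\newcommand{\Mb}{\overline{\mathsf M}}
\newcommand{\Bb}{\overline B}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\irr}{\mathrm{irr}}
\title{On homomorphisms between surface mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mapping class groups, branched coverings, moduli spaces of curves}

\begin{document}
\maketitle

\begin{quote}
{\footnotesize ABSTRACT: We show that a homomorphism from a mapping class group of genus at least three onto an infinite subgroup of finite index in any mapping class group is obtained by forgetting punctures. More generally, every homomorphism with infinite irreducible image is induced by a branched covering. No restriction is placed on the target surface.}
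\end{quote}

\section{Introduction}

Let $S$ be a connected oriented surface of genus $g$ with $n$ punctures, and let $\bar S$ be the closed surface obtained by filling them in. We write $\M_S$ for the group of isotopy classes of orientation preserving diffeomorphisms of $S$, and $\PM_S$ for the subgroup fixing every puncture. The holes of \cite{k} play the role of our punctures. A subgroup of $\M_S$ is called irreducible if it preserves no nonempty multicurve.

Let $S'$ be a second such surface, of genus $g'$. By a \emph{covering} we mean a branched covering $p:\bar S'\to\bar S$, preserving or reversing orientation, such that its critical values and the images of the punctures of $S'$ are punctures of $S$. A homomorphism $\phi$ from a subgroup of $\M_S$ to $\M_{S'}$ is \emph{induced by} $p$ if every $\gamma$ and $\phi(\gamma)$ have representatives with $p\circ\phi(\gamma)=\gamma\circ p$. Coverings of degree one induce the homomorphisms that forget punctures. Coverings of higher degree can also induce homomorphisms defined on all of $\M_S$ \cite{als}.

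M.~Korkmaz \cite{k} proved that, with a few exceptions, an endomorphism of $\M_S$ whose image has finite index is an automorphism. Later results allow different surfaces, but bound $g'$ in terms of $g$. W.~Harvey and Korkmaz \cite{hk} treated closed surfaces with $g'<g$, and J.~Aramayona and J.~Souto \cite{as} treated $g\geq6$, $g'\leq2g-1$. The widest range known to us is that of R.~De Pool \cite{dp}, who classified homomorphisms of pure mapping class groups for $g\geq4$ and $g'\leq6\cdot2^{g-4}$. In that range the nontrivial irreducible ones forget punctures, and so do the nonconstant holomorphic maps between moduli spaces \cite{ds}. S.~Antonakoudis, Aramayona and Souto \cite[Question 1.3]{aas} asked whether, for $g\geq3$, irreducible homomorphisms always come from holomorphic maps. The analogous problem for braid groups was recently settled in \cite{dhms}.

Here we remove the bound on $g'$ altogether. For $g\geq3$ and any $S'$, we prove that every homomorphism from $\M_S$ or $\PM_S$ to $\M_{S'}$ with infinite irreducible image is induced by a covering. If the image has finite index, the covering has degree one. This last statement is false in every genus less than three. For $g\geq4$ both results hold for any finite index subgroup of $\M_S$, provided that some power of a nonseparating Dehn twist has image of infinite order. We also answer the question of \cite{aas} affirmatively, up to complex conjugation, and determine all holomorphic maps between moduli spaces whose domain has genus at least three.

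The proof starts from a theorem of G.~Daskalopoulos and C.~Mese \cite{dm}, which leads to an equivariant holomorphic map of Teichm\"uller spaces. Its behaviour at the boundary of moduli space yields an equivariant embedding $H_1(\bar S)\to H_1(\bar S')$, and from this we construct the covering. The treatment of harmonic maps of rank two follows the strategy of \cite{ct}. The use of nef divisors is modelled on \cite{gkm}. The use of Rudin's theorem goes back to V.~Markovic \cite{ma}, and F.~Benirschke and C.~Serv\'an \cite{bs} showed earlier that \emph{isometric} holomorphic embeddings of Teichm\"uller spaces come from coverings.

\section{Preliminaries}

From now on $g\geq3$, the surface $S'$ has negative Euler characteristic, $\Lambda$ is a subgroup of finite index in $\M_S$, and $\phi:\Lambda\to\M_{S'}$ is a homomorphism with infinite image. Curves are simple, essential and taken up to isotopy, and $t_a$ is the Dehn twist about $a$. We assume that one of the following holds.
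\begin{itemize}
\item[(A)] $\Lambda$ contains $\PM_S$.
\item[(B)] $g\geq4$, and for some nonseparating $a$ some power of $t_a$ lying in $\Lambda$ has image of infinite order.
\end{itemize}

Let $\Gamma'$ be the subgroup of $\PM_{S'}$ acting trivially on $H_1(S';\Z/3)$. It is torsion free and its elements are \emph{pure} \cite{i}. In particular, an element preserving a multicurve preserves each of its curves and each side, and is trivial or of infinite order on each complementary component. Fix a normal subgroup $\Gamma$ of finite index $N$ in $\M_S$, contained in $\phi^{-1}(\Gamma')$ and in the corresponding level three subgroup of $\PM_S$.

Let $\T_S$ denote Teichm\"uller space. Then $B=\T_S/\Gamma$ is a smooth quasi-projective variety. Let $\Bb$ be the normalization in $B$ of the Deligne--Mumford space $\Mb_{g,n}$. Divisor classes have rational coefficients, and we use the standard classes $\lambda,\psi_j,\delta_{\irr},\delta_{i,I}$ \cite{acg}, with the convention $\delta_{0,\{j\}}=-\psi_j$.

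Pulling back complex structures by an orientation preserving covering $p$ defines a holomorphic map $f_p:\T_S\to\T_{S'}$. Its codifferential is the push-forward $p_*$ of quadratic differentials.

\begin{thm}\label{dm}
Let $X$ be a complete K\"ahler manifold of finite volume with finitely generated fundamental group, and let $\pi_1(X)\to\M_{S'}$ be a homomorphism whose image contains two independent pseudo-Anosov elements. Give $\T_{S'}$ the Weil--Petersson metric. If there is an equivariant map $\widetilde X\to\T_{S'}$ of finite energy, then there is a pluriharmonic one. The latter is holomorphic or antiholomorphic if its real rank is at least three at some point.
\end{thm}

\begin{thm}\label{rigid}
Two nonconstant holomorphic maps from the universal cover of a smooth connected quasi-projective variety to a Teichm\"uller space coincide if they are equivariant under the same homomorphism to the mapping class group.
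\end{thm}

\begin{thm}\label{gkm}
Let $h\geq2$ and let $D=x\lambda-b_{\irr}\delta_{\irr}-\sum b_{i,I}\delta_{i,I}$ be nef on $\Mb_{h,k}$. Then
\[
x-12b_{\irr}+b_{1,\emptyset}\geq0,\qquad 2b_{\irr}\geq b_{i,I}\quad(0<i<h).
\]
If $h\geq3$, then all the $b$'s are nonnegative and $b_{0,I\cup J}\leq b_{0,I}+b_{0,J}$ for disjoint $I,J$. The first expression is a positive multiple of the degree of $D$ on a family of elliptic tails. For $h\geq3$, $b_{\irr}$ is its degree on the family given by a four-holed sphere with connected complement.
\end{thm}

\begin{thm}\label{hv}
In a surface of genus at least three, consider one-holed tori joined by an arc to a given boundary component. The graph with these as vertices, and with edges for disjointness, is connected.
\end{thm}

\begin{thm}\label{rudin}
Let $\mu,\nu$ be finite positive measures, and let $F,G$ be integrable maps to $\C^k$. If $\int|1+\ell\circ F|\,d\mu=\int|1+\ell\circ G|\,d\nu$ for every linear form $\ell$, then $F_*\mu=G_*\nu$.
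\end{thm}

Theorem \ref{dm} is \cite[Theorem 1.2 and Corollary 1.3]{dm}. Theorem \ref{rigid} is due to Y.~Imayoshi and H.~Shiga \cite{is} for curves, and the general case follows by restriction to curves; see \cite{aas}. Theorem \ref{gkm} is part of \cite[Theorems 2.1 and 2.2]{gkm}, Theorem \ref{hv} is from \cite[\S5.3]{hv}, and Theorem \ref{rudin} is W.~Rudin's \cite{r}.

We note a consequence of Theorem \ref{gkm}. If the $b$'s are nonnegative, then $x\geq10b_{\irr}\geq0$, so that
\begin{equation}\label{zero}
x=0\quad\Longrightarrow\quad b_{\irr}=0\ \text{ and }\ b_{i,I}=0\ \ (0<i<h).
\end{equation}

The next lemma is essentially due to M.~Bridson \cite{br}. In the one after it, the case $k=2$ is a form of an example of S.~Keel \cite[Theorem 3.0]{ke}.

\begin{lemma}\label{twist}
For every curve $a$, every homomorphism from the centralizer of $t_a^N$ in $\Gamma$ to $\R$ vanishes on $t_a^N$. The element $\phi(t_a^N)$ is a multitwist, possibly trivial.
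\end{lemma}

\begin{proof}
Some component of $S-a$ has genus at least two. The pure mapping classes supported in it form a group with finite abelianization, in which $t_a$ is central. The transfer from its intersection with $\Gamma$ gives the first claim. If $\phi(t_a^N)$ had a pseudo-Anosov component, the logarithm of the factor by which the centralizer scales the unstable lamination would contradict that claim.
\end{proof}

\begin{lemma}\label{keel}
Let $C$ be a closed Riemann surface of genus $h\geq2$ and let $k\in\{2,3\}$. Let $C[k]$ be the space of stable $k$-pointed curves with underlying curve $C$, let $L$ be the cotangent line bundle at the first point, and let $\delta=\delta_{0,\{1,2\}}\subset C[k]$. No positive power of $L$ is holomorphically trivial on a neighbourhood of $\delta$.
\end{lemma}

\begin{proof}
Call the points $x$, $y$ and, if $k=3$, $e$. Sections of $L$ are differentials in $x$ with simple poles allowed at the other points, and the residue at $x=y$ trivializes $L$ on $\delta$. Since $\delta$ is compact, a trivialization of a power of $L$ is, up to a constant, a power of a section $\eta$ with residue one. For $y\neq e$, write in a local coordinate
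\[
\eta=\Big(\frac1{x-y}+\alpha+O(x-y)\Big)dx .
\]
In another coordinate $w$ we have $\alpha=\alpha_ww'+w''/2w'$. Hence $2\alpha\,dy$ defines a holomorphic connection on the tangent bundle $T_C$, away from $e$. For $k=2$ this is impossible, because $\deg T_C\neq0$.

Let $k=3$. Near $y=e$ the divisor $\delta$ has equation $(x-y)/(y-e)=0$, and $\big(\frac1{x-y}-\frac1{x-e}\big)dx$ is another local section with residue one. Comparing it with $\eta$ shows that $\alpha$ has at most a simple pole at $y=e$. By the residue theorem we obtain a holomorphic connection on $T_C((2h-2)e)$, depending holomorphically on $e\in C$. Its monodromy is a holomorphic map $C\to(\C^*)^{2h}$, hence constant. So the linear equivalence class of $(2h-2)e$ does not depend on $e$, which is absurd.
\end{proof}

\section{Holomorphic maps}

\begin{prop}\label{hol}
Suppose that $\phi(\Lambda)$ is irreducible. After reversing the orientation of $S'$ if necessary, there is a nonconstant holomorphic $\phi$-equivariant map $f:\T_S\to\T_{S'}$.
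\end{prop}

\begin{proof}
An infinite irreducible subgroup contains a pseudo-Anosov element, and contains two independent ones unless it is virtually cyclic \cite{i}. Our image is not virtually cyclic. In case (A) this is because $\PM_S$ is perfect, and in case (B) because the image also contains a nontrivial multitwist.

Choose a smooth projective compactification $\widetilde B\to\Bb$ of $B$ with normal crossing boundary. Give $B$ a complete K\"ahler metric of Poincar\'e type. It has finite volume and dominates a smooth metric on $\widetilde B$. The Weil--Petersson completion $\overline\T_{S'}$ is a CAT(0) space \cite{dw}. Cover $\widetilde B$ by finitely many polydiscs $V$ for which the image of $\pi_1(V\cap B)$ in $\Gamma$ consists of multitwists along one multicurve. By Lemma \ref{twist} and purity, each such group fixes a point of $\overline\T_{S'}$. Taking barycentres of these points, with weights given by a partition of unity on $\widetilde B$, we get a $\Gamma$-equivariant Lipschitz map $v:\T_S\to\overline\T_{S'}$.

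Let $w:\T_S\to\T_{S'}$ be any smooth $\Gamma$-equivariant map. Choose a smooth function $\epsilon:B\to(0,1)$ with $\epsilon|dw|+d(v,w)|d\epsilon|\leq1$. Move $v$ the fraction $\epsilon$ of the way along the geodesic to $w$. The resulting map is Lipschitz, and it takes values in $\T_{S'}$ \cite{dw}. Theorem \ref{dm} therefore gives a $\Gamma$-equivariant pluriharmonic map $u$ of finite energy.

If $u$ has rank at most one everywhere, its image lies in a geodesic \cite[Theorem 3]{sa}. Then $\phi(\Gamma)$ is virtually cyclic, which we have excluded.

Suppose that the maximal rank is two. Pluriharmonicity implies that the curvature tensor satisfies $R(duX,duY)du\bar Z=0$ for $X,Y,Z$ of type $(1,0)$. Since sectional curvatures are negative, $du(T^{1,0})$ is one-dimensional at each point of rank two. So $\ker du$ is a complex hyperplane there. By Sard's theorem and the coarea formula, uncountably many nonempty fibres of $B\to\T_{S'}/\Gamma'$ consist of points of rank two and have finite volume. By Bishop's extension theorem and Chow's theorem, they are algebraic hypersurfaces of $B$. Choose a component of each.

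Let $H$ be an irreducible subvariety of the Chow variety of $\widetilde B$, of least dimension among those containing uncountably many of these components. They are Zariski dense in $H$, so two general members of $H$ are irreducible and disjoint in $B$. Take a curve in $H$ through a general pair of points. Exactly one of its members passes through a general point of $B$, so they are the fibres of a rational map $\pi$ from $B$ to a smooth curve. This map is a morphism, since the fibres would meet at a point of indeterminacy. A general member of $H$ misses the general fibre, and so lies in a fibre. Hence some general fibre $F$ of $\pi$ is one of our hypersurfaces.

The image $K$ of $\pi_1(F)$ is a finitely generated normal subgroup of $\Gamma$, and $\phi(K)=1$. The quotient $\Delta=\Gamma/K$ is the fundamental group of the base orbifold of $\pi$. As $\phi(\Gamma)$ is not virtually abelian, $\Delta$ is a nonelementary Fuchsian group. In case (B), some $t_a^N$ has infinite order in $\Delta$. Its centralizer there is cyclic, contradicting Lemma \ref{twist}.

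In case (A), let $\gamma\in\PM_S$. The image of $\gamma K\gamma^{-1}$ in $\Delta$ is finitely generated and normal. It has infinite index, because $\phi$ kills it, so it is trivial. Thus $\pi\circ\gamma$ lifts on a general fibre to a holomorphic map into the disc, and is constant there. Therefore $\PM_S$ permutes the fibres and acts on the disc, extending the action of $\Gamma$. But commutation is transitive on the nontrivial elements of $PSL_2(\R)$, and the disjointness graph of nonseparating curves is connected. So every homomorphism $\PM_S\to PSL_2(\R)$ has abelian, hence trivial, image. This is a contradiction.

Thus the rank is at least three somewhere, and we may assume that $f=u$ is holomorphic. For $\gamma\in\Lambda$, the map $\phi(\gamma)^{-1}f\gamma$ is also holomorphic and $\Gamma$-equivariant. It equals $f$ by Theorem \ref{rigid}.
\end{proof}

\section{Images of Dehn twists}

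In this section and the next two, $f:\T_S\to\T_{S'}$ is a nonconstant holomorphic $\phi$-equivariant map. For a curve $a$ write
\[
\phi(t_a^N)=\prod_{c\in\hat a}t_c^{\,Nm(a,c)},
\]
where $\hat a$ is a possibly empty multicurve and $m(a,c)\neq0$ for $c\in\hat a$. Put $m(a,c)=0$ for other $c$. For a multicurve $A$, let $\hat A$ be the union of the $\hat a$ for $a\in A$. It is a multicurve.

A point of $\Bb$ at which $A$ is pinched has a neighbourhood that is a finite quotient of a polydisc. The coordinates include $N$-th roots $\tau_a$ of the smoothing parameters of the nodes $a\in A$. The Teichm\"uller metric dominates a multiple of the Weil--Petersson metric, so $\T_{S'}/\Gamma'$ is hyperbolically embedded in its compactification. Hence $f$ extends over the polydisc \cite[\S6.3]{ko}, and it induces a morphism $\bar f$ on $\Bb$. By purity, the local monodromy consists of twists about the nodes of the limit curve. So the extension lifts to the Kuranishi space of that curve. By the Picard--Lefschetz formula, the smoothing parameter of a node $c$ pulls back to a unit times $\prod\tau_a^{Nm(a,c)}$. In particular $m\geq0$, and the nodes of the limit curve are exactly the curves of $\hat A$.

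Let $\Bb_A$ be the normalized closed stratum of $A$. It is finite over the product of the spaces $\Mb_R$, where $R$ runs over the components of $S-A$. Let $\Bb_R$ be a slice of it, obtained by fixing smooth curves in the other factors. Each component $Z$ of $S'-\hat A$ defines a morphism $\Bb_A\to\Mb_Z$.

The two sides $c^\pm$ of a curve $c\in\hat A$ give cotangent classes $\psi_{c^\pm}$ on $\Bb_A$, which are nef. The normal bundle of the locus where a node persists is the product of the tangent lines to its two branches. The formula for smoothing parameters therefore gives, for $c\in\hat a$,
\begin{equation}\label{normal}
\psi_{c^+}+\psi_{c^-}=m(a,c)(\psi_{a^+}+\psi_{a^-})-\sum_b m(b,c)\,\delta_b
\end{equation}
in $\mathrm{Pic}(\Bb_a)\otimes\Q$. Here $b$ runs over the curves of $S-a$ modulo the stabilizer of $a$ in $\Gamma$, and $\delta_b$ is defined by the smoothing parameter of $b$.

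Let $\Gamma_R$ consist of the elements of $\Gamma$ supported in $R$. We say that $R$ \emph{moves} $Z$ if $\phi(\Gamma_R)$ acts nontrivially on the punctured surface $Z$. By purity and Liouville's theorem, this happens exactly when $\Bb_R\to\Mb_Z$ is nonconstant.

\begin{lemma}\label{move}
A component $Z$ of $S'-\hat A$ is moved by at most one component $R$ of $S-A$. If the side $c^+$ of $c\in\hat A$ lies in $Z$, then $\psi_{c^+}$ is numerically nontrivial on $\Bb_R$ if $R$ moves $Z$, and is zero otherwise.
\end{lemma}

\begin{proof}
If $R$ moves $Z$, then by Theorem \ref{rigid} the map $\T_R\to\T_Z$ does not depend on the points fixed in the other factors. This proves the first claim.

In that case, take a complete curve in $\Bb_R$ that meets the open stratum and over which $Z$ varies. On the resulting fibred surface, the relative dualizing sheaf twisted by the marked sections has positive square, since $\kappa_1$ is ample \cite{acg}. It has degree zero on the section $c^+$. By the Hodge index theorem this section has negative square, so $\psi_{c^+}$ has positive degree. If $R$ does not move $Z$, then $\psi_{c^+}$ is pulled back from a point.
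\end{proof}

Let $\hat R$ be the union of the components moved by $R$. If $b$ is a curve in the interior of $R$, each curve of $\hat b$ not in $\hat A$ lies in $\hat R$, because $\phi(t_b^N)$ twists about it. With Lemma \ref{move}, this shows that $\hat R$ does not depend on the choice of $A\supset\partial R$. It also follows that nested subsurfaces have nested sets $\hat R$, and that subsurfaces with disjoint interiors have disjoint ones.

We use three kinds of subsurfaces of $S$, all \emph{unpunctured and with connected complement}. A \emph{pair of pants} is a three-holed sphere, a \emph{lantern} is a four-holed sphere, and a \emph{handle} is a two-holed torus. Such a subsurface is \emph{at} $a^+$ if $a$ is one of its boundary curves and it lies on the side $a^+$.

For nonseparating $a$, the map $\Bb_a\to\Mb_{g-1,n+2}$ is a Galois covering. The average of a class over the Galois group descends to $\Mb_{g-1,n+2}$, and averaging preserves nefness.

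\begin{lemma}\label{side}
Let $a$ be nonseparating and let $c\in\hat a$. If $b$ is a curve of $S-a$ with $c\in\hat b$, then $b$ cuts off a subsurface of genus zero from $S-a$. If $W$ is a lantern or a handle at $a^+$, then at least one side of $c$ lies in $\hat W$.
\end{lemma}

\begin{proof}
The average of (\ref{normal}) is nef, and its right side has $x=0$ and nonnegative $b$'s. So the first claim follows from (\ref{zero}). No curve in $W$ or $\partial W$ cuts off a subsurface of genus zero from $S-a$. Hence (\ref{normal}) restricts on $\Bb_W$ to $\psi_{c^+}+\psi_{c^-}=m(a,c)\psi_{a^+}\neq0$, and Lemma \ref{move} applies.
\end{proof}

\begin{lemma}\label{nonempty}
In case (A), $\hat a\neq\emptyset$ for every nonseparating curve $a$.
\end{lemma}

\begin{proof}
Otherwise $\hat a=\emptyset$ for all such $a$. Let $W$ be a lantern or a handle. Since $g\geq3$, it has a translate $W'$ under $\PM_S$ with disjoint interior. All their boundary curves are nonseparating, so at most one of $W,W'$ moves $S'$. By equivariance neither does, and $\bar f$ is constant on $\Bb_W$.

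The map $\bar f$ descends to a nonconstant morphism from $\Mb_{g,n}$ to the coarse moduli space of stable curves with unordered marked points. Let $D\neq0$ be the pull-back of an ample class. It has degree zero on elliptic tails and on the family given by a lantern. By Theorem \ref{gkm}, $D=-\sum b_{0,I}\delta_{0,I}$, and by subadditivity $b_{0,\{j\}}>0$ for some $j$.

Let $C$ have genus $g-1$. Map $C[2]$ to $\Mb_{g,n}$ by taking the first point as the $j$-th marked point, and attaching at the second a fixed genus one curve carrying the other marked points. The image misses $\delta_{0,I}$ for $|I|\geq2$, so $D$ pulls back to a positive multiple of $L$. Some power of $L$ is therefore generated by global sections. As $L$ is trivial on $\delta$, that power is trivial near $\delta$. This contradicts Lemma \ref{keel}.
\end{proof}

Thus in both cases $\hat a\neq\emptyset$ for some nonseparating $a$.

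\section{The action on homology}

We identify an orientation of a curve $a$ with the choice of a positive side $a^+$.

\begin{prop}\label{orient}
One can assign to each oriented nonseparating curve $a$ an orientation of every curve of $\hat a$, in a $\Gamma$-equivariant way, with the following properties.
\begin{enumerate}
\item Reversing $a$ reverses these orientations.
\item Let $Q$ be a pair of pants lying on the positive side of each of its boundary curves. Then some union $I(Q)$ of components of $S'-\widehat{\partial Q}$ contains the positive sides of the curves of $\widehat{\partial Q}$ and none of their negative sides.
\item For some $a$, the sum $F(a)\in H_1(\bar S';\Z)$ of the oriented curves of $\hat a$ is nonzero.
\end{enumerate}
\end{prop}

By Lemma \ref{side}, the three boundary curves of $Q$ have no curve of $S'$ in common in their images, so (2) makes sense.

\begin{proof}[Proof for $g\geq4$]
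Let $c\in\hat a$. Every handle $U$ at $a^+$ has interior disjoint from some handle at $a^-$. By Lemma \ref{side}, exactly one side of $c$ lies in $\hat U$. Handles at $a^+$ are the regular neighbourhoods of $a^+$ together with a tethered torus in $S-a$. Two disjoint tethered tori leave room for a handle at $a^-$, since $S-a$ has genus at least three. So they determine the same side of $c$. By Theorem \ref{hv}, all handles at $a^+$ determine the same side, which we call $c^+$. The handles at $a^-$ determine $c^-$. This proves (1).

Number the points $a^+,a^-$ of $\Mb_{g-1,n+2}$ as $1,2$. The averages of $\psi_{c^+}$ and $\psi_{c^-}$ are nef, and their sum is the average of the right side of (\ref{normal}). By Theorem \ref{gkm} and (\ref{zero}), the average of $\psi_{c^+}$ has the form $-\sum b_I\delta_{0,I}$, with $b_{\{j\}}=0$ for $j\neq1,2$. It vanishes on the slice of a handle at $a^-$, because no such handle moves the component containing $c^+$. Hence $b_{\{2\}}=0$. By subadditivity, $b_I=0$ unless $1\in I$.

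Let $Q$ be a pair of pants at $a^+$. On the slice of $S-Q$ the class $\psi_1$ is trivial, and this slice misses the boundary divisors $\delta_{0,I}$ with $1\in I$. So the average of $\psi_{c^+}$ vanishes there. Being nef, $\psi_{c^+}$ is numerically trivial on $\Bb_{S-Q}$. Thus $c^+$ does not lie in $\widehat{S-Q}$. The side $c^-$ does, since $S-Q$ contains a handle at $a^-$. Hence (2) holds, with $I(Q)$ the union of the components not moved by $S-Q$.

Write $\partial Q=\{a,b,d\}$, and let $Z$ be the component of $I(Q)$ containing $c^+$. We claim that \emph{$Z$ has a boundary curve in $\hat b$}. Suppose not. Choose a pair of pants $Q'\subset S-Q$ with boundary $a^-,d^-,e'$. Let $R\supset Q$ be an unpunctured subsurface of genus $g-2$ with boundary $a^+,d^+,e$, where $e=e'$ if $n=0$, and otherwise $e$ and $e'$ bound an annulus containing all the punctures. Put $A=\{a,d,e,e'\}$. Since $S-Q$ does not move $Z$, the surface $Z$ is a component of $S'-\hat A$.

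The side $c^-$ lies in $I(Q')$, so $\psi_{c^-}=0$ on $\Bb_R$. Also $\psi_{a^-}=0$ there, and by Lemma \ref{side} no $\delta$ term of (\ref{normal}) meets $\Bb_R$. Therefore
\[
\psi_{c^+}=m(a,c)\,\psi_{a^+}\quad\text{in }\mathrm{Pic}(\Bb_R)\otimes\Q .
\]
Let $D_b\subset\Bb_R$ be the divisor where $b$ is pinched. The surface $Z$ acquires no node along $b$ and is not moved by $R-Q$. So $\Bb_R\to\Mb_Z$ maps $D_b$ to a point. Consequently a power of the cotangent line bundle at $a^+$ is trivial near $D_b$.

Now $D_b$ is a connected component of the preimage of $\delta_{0,\{1,2\}}$ under the finite map $\Bb_R\to\Mb_{g-2,3}$, where $1,2$ stand for $a^+,d^+$. Indeed, any two distinct curves of $R$ enclosing just these two points intersect. Taking the norm of the trivialization over a small analytic neighbourhood, we trivialize a power of the first cotangent line bundle near $\delta_{0,\{1,2\}}$. Since $g-2\geq2$, this contradicts Lemma \ref{keel} and proves the claim.

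By symmetry $Z$ also has a boundary curve in $\hat d$. Crossing it, we enter a component of $I(Q')$. By the claim, that component contains the negative side of a curve of $\hat a$. So the positive side of any curve of $\hat a$ is joined in $S'-\hat a$ to the negative side of some curve of $\hat a$. If $\hat a\neq\emptyset$, repeating this gives a loop that crosses $\hat a$ at least once, and always in the positive direction. Hence $F(a)\neq0$.
\end{proof}

\begin{proof}[Proof for $g=3$]
We are in case (A), so $\hat a\neq\emptyset$ for every nonseparating $a$. Take six curves $a_{ij}$ cutting $S$ into three-holed spheres $Q_1,\dots,Q_4$, where $a_{ij}$ lies between $Q_i$ and $Q_j$, and all punctures lie in $Q_4$. Let $P$ be this multicurve and put $R_{ij}=Q_i\cup Q_j$. The six multicurves $\hat a_{ij}$ have no curve in common, by Lemma \ref{side}.

Let $\{i,j,k,l\}=\{1,2,3,4\}$. Each of $R_{ij},R_{kl}$ contains a lantern at any one of its boundary curves. By Lemma \ref{side}, each curve of $\widehat{\partial R_{ij}}$ has one side in $\hat R_{ij}$ and the other in $\hat R_{kl}$. So every component $Z$ of $S'-\hat P$ lies in exactly one of these two sets. In this way $Z$ selects one edge from each of the three pairs of opposite edges of the complete graph on $\{1,2,3,4\}$. The selected edges form a star or a triangle.

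Both sides of a curve of $\hat a_{ij}$ select $ij$, and crossing that curve changes the other two selections. This takes the star at $i$ to the star at $j$, and takes triangles to triangles. As $S'$ is connected, either all the selections are stars or all are triangles.

Suppose that they are triangles. By connectedness, some $Z$ has boundary curves in two different $\hat a_{ij}$. Renumbering for this paragraph only, let these be $c_1\in\hat a_{13}$ and $c_2\in\hat a_{23}$. Then $Z$ selects $13$, $23$ and $12$. Choose a curve $b$ in $R_{34}$ separating $a_{13},a_{14}$ from $a_{23},a_{24}$. The curves $a_{12}$ and $b$ cut $S$ into subsurfaces $V_1\supset Q_1$ and $V_2\supset Q_2$. The connected set $Z\cup c_1\cup c_2$ misses $\hat a_{12}$. It also misses $\hat b$, which lies in $\hat R_{34}$ by Lemma \ref{side}. But $c_1\subset\hat V_1$ and $c_2\subset\hat V_2$, contradicting Lemma \ref{move}.

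So all selections are stars. Let $I_i$ be the union of the components selecting the star at $i$. It is a union of components of $S'-\widehat{\partial Q_i}$ containing exactly one side of each curve of $\widehat{\partial Q_i}$. There are only two such unions, and they are complementary. Let $\mu$ be the hyperbolic area on $S'$, normalized to have total mass one. An element of $\PM_S$ permutes $Q_1,Q_2,Q_3$ cyclically, so
\begin{equation}\label{area}
0<\mu(I_1)<1/3 .
\end{equation}
Every pair of pants $Q$ occurs as $Q_1$. Define $I(Q)$ to be the smaller of the two unions, so that $I(Q)=I_1$ for every choice of $P$.

If $Q$ lies in a lantern $W$, we can choose $P$ with $R_{12}=W$, and so $I(Q)\subset\hat W$. For $Q$ at $a^+$ and $c\in\hat a$, let $\sigma(Q)$ be the side of $c$ in $I(Q)$. Then $\sigma$ takes the same value on two pairs of pants at $a^+$ lying in a common lantern, and we call these adjacent.

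We show that the resulting graph is connected, by the method of \cite{pu}. The pure mapping class group of $S-a$ acts transitively on its vertices. This group is generated by twists about nonseparating curves, any two of which meet at most once \cite[\S4.4]{fm}. Join $a^+$ to one of these curves, $x_0$, by an arc otherwise missing them all. Let $Q$ be a neighbourhood of $a^+$, the arc and $x_0$. For a generator $t_x$, either $t_x(Q)=Q$, or $Q$ and $t_x^{\pm1}(Q)$ lie in a handle at $a^+$. In the second case, a nonseparating curve of $S-a$ outside that handle, tethered to $a^+$, gives a vertex adjacent to both. So the graph is connected and $\sigma$ is constant. Call its value $c^+$. Then (2) holds, and (1) follows by considering lanterns at $a^+$ and $a^-$ with disjoint interiors.

Suppose that $F$ vanishes. For each oriented $a$ there is then a locally constant function $h_a:S'-\hat a\to\Z$ that increases by one across each curve towards its positive side. Its mean $\int h_a\,d\mu$ is well defined in $\R/\Z$. The construction is equivariant under $\PM_S$, which is transitive on oriented nonseparating curves. So this mean is a constant $\varepsilon$, and (1) gives $2\varepsilon=0$. If $\partial Q=\{a,b,d\}$, then $h_a+h_b+h_d$ differs from the indicator function of $I(Q)$ by an integer. Hence $\mu(I(Q))\equiv3\varepsilon$ lies in $\frac12\Z$, contradicting (\ref{area}).
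\end{proof}

\begin{lemma}\label{homology}
There is a $\Gamma$-equivariant embedding of $H=H_1(\bar S;\Q)$ into $H_1(\bar S';\Q)$.
\end{lemma}

\begin{proof}
Let $E$ be the rational vector space spanned by symbols $[a]$, for oriented nonseparating curves $a$, subject to two relations. Reversing $a$ changes the sign of $[a]$, and the oriented boundary of a pair of pants sums to zero. By Proposition \ref{orient}, $F$ defines a nonzero equivariant map $E\to H_1(\bar S';\Q)$.

Take a disc with points $1,\dots,8$ in cyclic order on its boundary. Attach bands running from $4$ to $2$, from $3$ to $1$, from $8$ to $6$ and from $7$ to $5$, and let $x_1,x_2,x_3,x_4$ be the corresponding loops. The result is a surface of genus two, which we embed in $S$. Each of the pairs
\[
(x_1x_2,\,x_3x_4),\quad(x_2x_3,\,x_4x_1),\quad(x_2,x_3),\quad(x_4,x_1)
\]
is represented by disjoint simple curves whose oriented band sum is their product. Thus
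\[
[x_1x_2]+[x_3x_4]=[x_1x_2x_3x_4]=[x_1]+[x_2]+[x_3]+[x_4].
\]
Apply a diffeomorphism that is supported near the torus filled by $x_3,x_4$ and reverses $x_3$, $x_4$ and $x_3x_4$. Adding the two relations gives $[x_1x_2]=[x_1]+[x_2]$. By change of coordinates,
\begin{equation}\label{transv}
[t_b(a)]=[a]+\langle b,a\rangle[b]
\end{equation}
whenever $a$ and $b$ meet at most once, with the appropriate sign convention for the intersection form.

Choose finitely many nonseparating curves, pairwise meeting at most once, whose twists generate $\PM_S$. By (\ref{transv}) their span in $E$ is invariant, so it is all of $E$. It follows that $\PM_S$ acts trivially on the kernel of $E\to H$. Also $E$ has no nonzero quotient on which $\Gamma$ acts trivially, since $t_b^N[a]-[a]=\pm N[b]$ when $a$ and $b$ meet once.

The $\Gamma$-module $H$ is absolutely irreducible. The $\Gamma$-module $H_1(\bar S';\Q)$ is semisimple by Deligne's theorem \cite{de}, because it is the monodromy of an algebraic family of curves over $B$. So $F(E)$ is a nonzero semisimple quotient of $E$ with no trivial summand, and must be isomorphic to $H$.
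\end{proof}

\section{Construction of the covering}

\begin{prop}\label{cover}
There is a covering $p$ such that $f=f_p$, and $\phi$ is induced by $p$.
\end{prop}

\begin{proof}
Fix $t\in\T_S$. Let $C$ and $X$ be the closed Riemann surfaces, with marked points, corresponding to $t$ and $f(t)$. Assume that $C$ is not hyperelliptic.

Lemma \ref{homology} and duality give an equivariant embedding $j:H^1(C;\R)\to H^1(X;\R)$. By the theorem of the fixed part \cite{de}, the Hodge components of $j$ are also equivariant. A component of type other than $(0,0)$ has a kernel, so it vanishes by irreducibility. Hence $j$ preserves Hodge types at every point of $\T_S$. It multiplies the intersection form by a constant, which is then positive, and we rescale to make this constant one. For a holomorphic one-form $\omega$ on $C$, put $\omega'=j(\omega)$. Then $\int_C|\omega|^2=\int_X|\omega'|^2$.

Let $\Pi$ be the codifferential of $f$ at $t$. It maps quadratic differentials on $X$ to quadratic differentials on $C$, where simple poles are allowed at marked points. By Royden's theorem that the Teichm\"uller and Kobayashi metrics agree, $\Pi$ does not increase $L^1$ norms. Since $j$ is flat and symplectic, Rauch's variational formula gives $\Pi(\omega'\eta')=\omega\eta$. Therefore
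\begin{equation}\label{ineq}
\int_C|\omega\eta|\leq\int_X|\omega'\eta'| .
\end{equation}
Let $\omega_1,\dots,\omega_g$ be an orthonormal basis. Average (\ref{ineq}) over independent uniformly distributed unit vectors $\omega,\eta$. The two sides become the same constant times $\int_C\sum|\omega_i|^2$ and $\int_X\sum|\omega_i'|^2$, and these are equal. So equality always holds in (\ref{ineq}).

Take $\eta=\omega_1$. Apply Theorem \ref{rudin} to the measures $|\omega_1|^2$, $|\omega_1'|^2$ and the maps $(\omega_i/\omega_1)_{i>1}$, $(\omega_i'/\omega_1')_{i>1}$. The two push-forward measures agree, so the map $X\to\mathbf P^{g-1}$ defined by the $\omega_i'$ has the canonical curve of $C$ as its image. This gives a holomorphic map $p:X\to C$, of degree $d$ say, and a meromorphic function $h$ with $\omega'=h\,p^*\omega$ for all $\omega$. The equality of measures says that $\sum_{p(x)=y}|h(x)|^2=1$ for almost all $y$. So $h$ is bounded, hence constant, and $h^{-2}=\theta d$ with $|\theta|=1$.

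We next show that, for every $q$ in the domain of $\Pi$, the differential $p_*q$ has poles only at marked points. For $\omega\neq0$, the functional $q\mapsto\int_C\Pi(q)\,\bar\omega/\omega$ has norm at most one, and takes the value $\theta\|p^*\omega^2\|$ at $p^*\omega^2$. The $L^1$ norm is differentiable at $p^*\omega^2$, so this functional equals $q\mapsto\theta\int_X q\,p^*(\bar\omega/\omega)$. Thus $r=\Pi(q)-\theta p_*q$ is an integrable meromorphic differential with
\[
\int_C r\,\bar\omega/\omega=0\qquad\text{for all }\omega\neq0 .
\]
Suppose that $r$ has a pole at $y$. As $C$ is not hyperelliptic, we can choose $\omega$ with simple zeros, one of them $y$ and the others not poles of $r$. Choose $\eta$ having no zero in common with $\omega$. Let $\rho$ be the density of the push-forward of $r\bar\eta/\eta$ under $z=\omega/\eta$. Using the forms $\omega-s\eta$, we get
\[
\int_{\C}\rho(z)\,\frac{\bar z-\bar s}{z-s}\,dA(z)=0\qquad\text{for all }s\in\C .
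\]
Applying $(\partial/\partial\bar s)^2$ in the sense of distributions gives $\rho=0$. But near $z=0$ the contribution of $y$ to $\rho$ is unbounded and the others are bounded. So $r$ has no poles, which proves the assertion about $p_*q$.

Let $y\in C$ be unmarked, let $w$ be a local coordinate at $y$, and let $v$ be the meromorphic lift of $\partial/\partial w$ near $p^{-1}(y)$. Let $D'$ be the divisor of marked points of $X$. For every $q$, the residues of $qv$ over $p^{-1}(y)$ sum to the residue of $(p_*q)\,\partial/\partial w$ at $y$, which is zero. By Serre duality, there is a meromorphic section $\xi$ of $T_X(-D')$ with the same principal parts as $v$ and no other poles. Then $dp(\xi)$ is a holomorphic section of the negative bundle $p^*T_C$, so $\xi=0$. Hence $v$ is a holomorphic section of $T_X(-D')$. This means that $p^{-1}(y)$ contains no critical point and no marked point. So $p$ is a covering in our sense, and $f(t)=f_p(t)$.

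This holds for all $t$ in an open set, and there are only countably many coverings up to isotopy. By Baire's theorem and analytic continuation, $f=f_p$ for a single $p$.

Finally, let $\gamma\in\Lambda$, choose representatives, and put $p_1=\gamma^{-1}\circ p\circ\phi(\gamma)$. Equivariance gives $f_{p_1}=f_p$. After changing the representative of $\phi(\gamma)$ by an isotopy, $p$ and $p_1$ are both holomorphic maps $X\to C$, and $p_*=p_{1*}$. For a holomorphic quadratic differential $q$ on $C$, we then have $p_*p_1^*q=(\deg p_1)q$, and so $\|p_*p_1^*q\|=\|p_1^*q\|$. Equality in the triangle inequality forces $p_1^*q$ to be proportional to $p^*q$. The bicanonical map of $C$ is an embedding, so $p_1=p$. Thus $\phi$ is induced by $p$.
\end{proof}

\section{Homomorphisms of mapping class groups}

We can now give the main result.

\begin{thm}\label{main}
Let $S$ and $S'$ be connected oriented surfaces of finite type and negative Euler characteristic, where $S$ has genus $g\geq3$. Let $\Lambda$ be a subgroup of finite index in $\M_S$, and let $\phi:\Lambda\to\M_{S'}$ be a homomorphism with infinite image. Suppose either that $\Lambda$ contains $\PM_S$, or that $g\geq4$ and some power of a nonseparating Dehn twist has image of infinite order.
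\begin{enumerate}
\item If $\phi(\Lambda)$ is irreducible, then $\phi$ is induced by a covering $\bar S'\to\bar S$.
\item If $\phi(\Lambda)$ has finite index in $\M_{S'}$, then $S'$ can be identified with $S$ with some punctures filled in, in such a way that $\phi$ is the forgetful homomorphism.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Propositions \ref{hol} and \ref{cover}.

An infinite subgroup of finite index is irreducible, so in (2) the homomorphism is induced by a covering $p$. The nonzero subspace $p^*H^1(\bar S;\Q)$ of $H^1(\bar S';\Q)$ is invariant under $\phi(\Lambda)$. The image of $\phi(\Lambda)$ has finite index in $Sp_{2g'}(\Z)$, and so acts irreducibly. Therefore $g'=g$, and $p$ has degree one by the Riemann--Hurwitz formula. It is the required identification.
\end{proof}

For $S'=S$ and $\Lambda=\M_S$, part (2) is the theorem of \cite{k} in genus at least three. If $S$ is closed, part (1) forces $S'$ to be closed and $g-1$ to divide $g'-1$. Proposition \ref{cover}, applied with $\Lambda=\PM_S$, also gives the following.

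\begin{cor}
For $g\geq3$, every nonconstant holomorphic map of orbifolds $\mathsf M_{g,n}\to\mathsf M_{g',n'}$ is induced by $f_p$ for some covering $p$.
\end{cor}

\medskip
\noindent{\bf Remark}: Write $S_{g,n}$ for the surface of genus $g$ with $n$ punctures. Part (2) of Theorem \ref{main} fails in each genus less than three. In genus two, $\M_{S_{2,0}}$ maps onto $\M_{S_{0,6}}$. In genus one, $SL_2(\Z)$ maps onto a subgroup of index four in $\M_{S_{0,4}}\cong(\Z/2)^2\rtimes PSL_2(\Z)$. In genus zero, the free group $\PM_{S_{0,4}}$ embeds with finite index in $SL_2(\Z)$.

The two cases left open in \cite{k} are also exceptions. The projections
\[
\M_{S_{0,4}}\to PSL_2(\Z)\quad\text{and}\quad \M_{S_{1,2}}\cong\PM_{S_{1,2}}\times\Z/2\to\PM_{S_{1,2}}
\]
are endomorphisms whose images have index four and two.

We have not classified reducible homomorphisms. For arbitrary finite index subgroups, we do not know whether Theorem \ref{main} holds in genus three, or without the hypothesis on Dehn twists. Removing that hypothesis would imply that no finite index subgroup of $\M_S$ maps onto a nonabelian free group, which to our knowledge is open.

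\end{document}
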